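\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathrm{E}}
\newcommand{\pr}{\mathrm{P}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{\bf Trace Regression on Finite Groups\\ in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study prediction from covariates that lie in a finite group. The goal is to compete
with every linear function of bounded nuclear norm in every unitary representation of
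the group, under an arbitrary joint distribution of covariates and labels. For abelian,
Pauli and symmetric groups of order at most $2^n$, and for every $2\le K\le n$, we reach
excess risk $\varepsilon$ with $m=n(2/\varepsilon)^{O(K)}$ examples in time
$2^{O(n/\log K)}\poly(m)$. At fixed accuracy, any superlinear sample size therefore
suffices for subexponential time. In particular, an arbitrary $n$-qubit state can be
learned under an arbitrary distribution of stabilizer measurements from $n^{1+\eta}$
copies in time $2^{O(n/\log\log n)}$, for any fixed $\eta>0$. The same bounds hold for
distribution-free agnostic learning of parities. The predictor is improper and takes
subexponential time to evaluate.
\end{abstract}

\section{Introduction}

Many prediction problems have covariates with a short description that act as very large
matrices. In quantum state learning, for example, a Pauli observable $X$ on $n$ qubits is
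described by $2n$ bits, while its expected outcome is $\tr(BX)$ for an unknown
$2^n\times2^n$ density matrix $B$. This is a trace regression model
\citep{negahban2011} whose coefficient has nuclear norm one. \citet{aaronson2007} proved
that $O(n)$ examples suffice to predict most measurements to fixed accuracy, whatever
their distribution. The known procedures for general states, including the online method
of \citet{aaronson2018}, take time exponential in $n$. Stabilizer states can be learned
in polynomial time from noiseless labels \citep{rocchetto2018}, but with noise that
problem already contains learning parity with noise \citep{gollakota2022}. As far as we
know, it has remained open whether arbitrary states can be learned in time $2^{o(n)}$
under arbitrary distributions, even for Pauli measurements.

More is known for parities, which are the characters of $\mathbb F_2^n$.
\citet{blum2003} learned them under random noise with time and sample size
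$2^{O(n/\log n)}$. \citet{kalai2008} obtained the same bounds in the distribution-free
agnostic model, where nothing is assumed about inputs or labels.
\citet{lyubashevsky2005} reduced the sample size to $n^{1+\eta}$ for uniform inputs, in
time $2^{O(n/\log\log n)}$, by using sums of examples as new examples.
\citet{kopparty2010} handled worst-case errors on unbiased linear codes. Extending the
use of sums to our setting meets three obstacles. First, for a general input
distribution, sums formed from a small sample need not resemble fresh examples, so a
rule fitted to them may overfit. Second, the fitted rule is improper. It predicts the
label of a sum, with an exponentially small advantage, and it has no coefficient vector
that could be applied to a single input. Third, Pauli matrices do not commute, so there
is no single hidden character to follow.

In this paper we give one algorithm for both problems. We regress the labels on the
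covariate by least squares, and solve the normal equations approximately in spectral
norm, for all unitary representations at once. The residual is allowed to depend on the
covariate in any way. The main step is a weak learner, which fits a rule to products of
examples from one sample. An operator norm estimate shows that the rule keeps a usable
correlation after at least half of the factors are replaced by examples from an
independent sample. A second moment argument then isolates one of the replaced factors.
This yields a predictor for single inputs whose advantage does not depend on $n$.

The closest work is that of \citet{kothari2026} and \citet{esfandiari2026}. The former
refutes, in subexponential time, linear systems over $\mathbb F_2$ with an arbitrary
matrix and random right-hand sides. The latter agnostically learns combinations of
exponentials with real frequencies on the Boolean cube in time $2^{O(n/\log\log n)}$,
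and reuses examples to lower the sample size to $2^{n^{1-o(1)}}$. Our results differ in
three ways. First, we allow noncommutative groups and representations of any dimension,
which is what the quantum application needs. Second, our sample size is linear in $n$
for fixed $K$ and $\varepsilon$, which is the optimal order. A refutation algorithm can
be converted into a learner by the reduction of \citet{kothari2018}, but that reduction
cubes the number of examples. For parities, our contribution is thus the linear
dependence on $n$, rather than a polynomial sample size in itself. Third, a single
trade-off attains the exponents of both \citet{blum2003} and \citet{lyubashevsky2005},
up to constant factors, with no assumption on the distribution.

\section{Method}\label{sec:method}

We begin with notation. Logarithms are to base two, $\sgn(0)=1$, and $\clip(v)$ is the
point of $[-1,1]$ nearest to $v$. For matrices, $\|\cdot\|$ is the spectral norm,
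$\|\cdot\|_*$ is the nuclear norm, and $\langle B,A\rangle=\mathrm{Re}\,\tr(B^*A)$. Let
$\Gamma$ be a group of order at most $2^n$ with identity $e$, and let $\lambda$ be its
left regular representation. For $\nu,\omega:\Gamma\to\mathbb R$, put
\[
(\nu*\omega)(z)=\sum_{xy=z}\nu(x)\omega(y),\qquad
\nu^\dagger(x)=\nu(x^{-1}),\qquad
\|\nu\|_{\op}=\Big\|\sum_x\nu(x)\lambda(x)\Big\|.
\]
A distribution $D$ of $(Z,R)\in\Gamma\times\{-1,1\}$ has \emph{signed measure}
$\nu_D(x)=\E(R\,1\{Z=x\})$. We write
\[
\bias(D)=\|\nu_D\|_{\op},\qquad \cor_D(h)=\E\{R\,h(Z)\}.
\]
A finite sample is identified with its empirical distribution.

We observe independent copies of $(X,Y)$, where $Y\in[-1,1]$ and
$X=(X_1,\ldots,X_s)\in\Gamma^s$. The main case is $s=1$; larger $s$ is used only in
Section~\ref{sec:quantum}. Functions and representations on $\Gamma$ are extended to
$\Gamma^s$ by averaging, so that $\rho(X)=s^{-1}\sum_i\rho(X_i)$. We compete with the
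predictors
\begin{equation}\label{eq:comparator}
f_B(X)=\langle B,\rho(X)\rangle ,
\end{equation}
where $\rho$ is any finite-dimensional unitary representation of $\Gamma$. Neither
$\rho$ nor $B$ is given to the learner. Writing down $B$ may already take exponential
time. We therefore look for a function $\hat f:\Gamma^s\to[-1,1]$ whose residual
$r=Y-\hat f(X)$ satisfies the approximate normal equations
\begin{equation}\label{eq:normal}
\|\E\{r\lambda(X)\}\|\le\varepsilon,\qquad
|\E\{r\hat f(X)\}|\le\varepsilon,\qquad
|\E\{r\sgn\hat f(X)\}|\le\varepsilon .
\end{equation}

The algorithm uses an \emph{elimination chain} of length $a$ and width $M$. This
consists of subsets $A_0=\Gamma,A_1,\ldots,A_a=\{e\}$ and key maps $\kappa_j$ on
$A_{j-1}$, each taking at most $M$ values, such that
\begin{equation}\label{eq:chain}
x,y\in A_{j-1},\quad \kappa_j(x)=\kappa_j(y)\quad\Longrightarrow\quad y^{-1}x\in A_j .
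\end{equation}
Given $\varepsilon\in(0,1]$ and a large absolute constant $C_0$, set
\begin{equation}\label{eq:param}
\begin{gathered}
\alpha=(\varepsilon/8)^{2^a},\qquad \beta=\alpha^2/16,\qquad \gamma=\beta^2/4,\qquad
b=\lceil1/\gamma\rceil,\\
\ell=\Big\lceil\frac{n}{a\log(1/\alpha)}\Big\rceil,\qquad
\zeta=\frac{\alpha^2\,2^{-n/(2\ell)}}{8},\qquad
m_0=\Big\lceil\frac{C_0\,n}{\zeta^2\gamma^3}\Big\rceil .
\end{gathered}
\end{equation}
The \emph{weak learner} receives examples from a distribution $D$ on
$\Gamma\times\{-1,1\}$ and has three steps.

\begin{itemize}
\item[1.] Draw independent samples $S_1$ and $S_2$ from $D$, each of size $m_0$. A
synthetic example is made by drawing $(Z_i,R_i)$, $i=1,\ldots,2\ell$, from $S_1$ with
replacement and forming
\begin{equation}\label{eq:synthetic}
\big(Z_1^{-1}Z_2Z_3^{-1}Z_4\cdots Z_{2\ell-1}^{-1}Z_{2\ell},\; R_1R_2\cdots R_{2\ell}\big).
\end{equation}
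Run the elimination procedure of Lemma~\ref{lem:elim} on synthetic examples, with
$\theta=(\varepsilon/4)^{2\ell}$. It returns $G:\Gamma\to\{-1,0,1\}$. Define the
multilinear form
\begin{equation}\label{eq:Lambda}
\Lambda(\omega_1,\ldots,\omega_{2\ell})
=\sum_{x_1,\ldots,x_{2\ell}}G(x_1^{-1}x_2\cdots x_{2\ell-1}^{-1}x_{2\ell})
\prod_{i=1}^{2\ell}\omega_i(x_i).
\end{equation}

\item[2.] Carry out $N=\lceil3\gamma^{-4\ell}\rceil$ independent trials. In a trial,
choose a position $j\in\{1,\ldots,2\ell\}$ uniformly. Independently for each $i\ne j$,
let $\omega_i$ be, with probability $1/3$ each,
\begin{itemize}
\item[(a)] the point mass $\delta_Z$ at a random input $Z$ of $S_1$;
\item[(b)] the signed measure of $b$ examples drawn from $S_2$ with replacement;
\item[(c)] the point mass $\delta_Z$ at a random input $Z$ of $S_2$.
\end{itemize}
Put $g(x)=\Lambda(\omega_1,\ldots,\omega_{j-1},\delta_x,\omega_{j+1},\ldots,\omega_{2\ell})$.
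Choose a sign uniformly, and choose $u$ uniformly among the multiples of $b^{-2\ell}$ in
$[0,1)$. The trial produces the candidate
\begin{equation}\label{eq:candidate}
h(x)=\pm\sgn\{g(x)\}\,1\{|g(x)|>u\}.
\end{equation}

\item[3.] Return a candidate that maximizes $\cor_{S_2}(h)$.
\end{itemize}

The final predictor is built by stagewise least squares. The clipped update and the extra
test against the sign of the current fit follow \citet{feldman2010}. Let $\delta$ be the
allowed failure probability, $T=\lceil64/\gamma^2\rceil+1$ and
$t=\lceil\log(2T/\delta)\rceil$. Start from $\hat f=0$ and perform at most $T$ rounds,
each on fresh examples. In a round, let $D$ be the law of $(X_J,R)$, where $J$ is an
independent uniform index in $\{1,\ldots,s\}$ and $R$ is a random sign with
$\E(R\mid X,Y,J)=r/2$. Run the weak learner $t$ times on $D$. For each of the $t$
outputs $h$, and also for $h=\hat f$ and $h=\sgn\hat f$, estimate $\E\{rh(X)\}$ to
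within $\gamma/16$ on a further sample. If all estimates are smaller than $\gamma/4$ in
absolute value, stop. Otherwise take an $h$ for which this fails and replace $\hat f$ by
\begin{equation}\label{eq:update}
\clip\{\hat f\pm(\gamma/8)h\},
\end{equation}
using the sign of the estimate.

\section{Theory}

This section gives the guarantees for the procedure. Running time counts arithmetic
operations, random draws, group operations and evaluations of keys. We use two
conditions.

\begin{itemize}
\item[(A1)] The examples are independent copies of $(X,Y)\in\Gamma^s\times[-1,1]$, and
$|\Gamma|\le2^n$ for a known integer $n\ge1$.
\item[(A2)] The learner is given an elimination chain of length $a$ and width $M$, with
$1\le a\le n$.
\end{itemize}
Condition (A1) places no restriction on the distribution of the covariate or on the
conditional distribution of the label. Condition (A2) concerns only the group. It holds,
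for instance, when $A_0\supseteq\cdots\supseteq A_a$ are subgroups with successive
indices at most $M$ and $\kappa_j(x)$ names the coset $xA_j$.

Our main result bounds the cost of solving the normal equations. The proofs of the
theorems and corollaries are in Appendix~\ref{app:proofs}.

\begin{theorem}\label{thm:main}
Under (A1) and (A2), let $\varepsilon\in(0,1]$ and $\delta\in(0,1)$. There is an
absolute constant $C$ such that the procedure of Section~\ref{sec:method} uses at most
\[
m=n\,(2/\varepsilon)^{Ca2^a}\log(2/\delta)
\]
examples, and its output satisfies \eqref{eq:normal} with probability at least
$1-\delta$. Training, and evaluating $\hat f$ at one point, take time
$\poly(M,2^{n/a},m,s)$.
\end{theorem}

The length $a$ governs the trade-off. A longer chain lowers the running time, and it
multiplies the sample size by a factor that does not depend on $n$. We next turn
\eqref{eq:normal} into bounds for regression and classification.

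\begin{theorem}\label{thm:risk}
Let $\hat f:\Gamma^s\to[-1,1]$ satisfy \eqref{eq:normal}. Then every predictor of the
form \eqref{eq:comparator} satisfies
\begin{equation}\label{eq:sq}
\E\{Y-\hat f(X)\}^2\le\E\{Y-f_B(X)\}^2+2\varepsilon(1+\|B\|_*).
\end{equation}
If $Y\in\{-1,1\}$, then in addition, for every classifier $c:\Gamma^s\to\{-1,1\}$,
\begin{equation}\label{eq:class}
\pr\{Y\ne\sgn\hat f(X)\}\le\pr\{Y\ne c(X)\}+\E|c(X)-f_B(X)|
+\frac{\varepsilon}{2}(1+\|B\|_*).
\end{equation}
\end{theorem}

Neither bound involves the dimension of $\rho$. It remains to find narrow chains. The
Pauli group on $q$ qubits consists of the $q$-fold tensor products of the identity and
the Pauli matrices, multiplied by powers of $\mathrm i=\sqrt{-1}$. Its order is
$2^{2q+2}$.

\begin{theorem}\label{thm:groups}
Let $\Gamma$ be a finite abelian group given as a product of cyclic groups, a Pauli
group, or a symmetric group, and let $n=\lceil\log|\Gamma|\rceil$. Under (A1), for every
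$2\le K\le n$, $\varepsilon\in(0,1]$ and $\delta\in(0,1)$, a solution of
\eqref{eq:normal} can be found with probability at least $1-\delta$ from
\[
m=n\,(2/\varepsilon)^{O(K)}\log(2/\delta)
\]
examples. Training and evaluation take time $2^{O(n/\log K)}\poly(m,s)$. The implied
constants are absolute.
\end{theorem}

For these groups, a product, an inverse or a key costs $\poly(n)$ bit operations.
Table~\ref{tab:regimes} lists four choices of $K$.

\begin{table}[ht]
\centering
\caption{Theorem~\ref{thm:groups} for fixed $\varepsilon$, $\delta$ and $s$. Here
$\eta\in(0,1)$ is any constant, and implied constants may depend on all four.}
\label{tab:regimes}
\medskip
\begin{tabular}{lll}\hline
$K$ & Examples & Time\\ \hline
a large constant & $O(n)$ & $O(2^{\eta n})$\\
tending slowly to infinity & any prescribed $\omega(n)$ & $2^{o(n)}$\\
a small multiple of $\log n$ & $O(n^{1+\eta})$ & $2^{O(n/\log\log n)}$\\
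$n^{\eta}$ & $2^{O(n^\eta)}$ & $2^{O(n/\log n)}$\\ \hline
\end{tabular}
\end{table}

\begin{remark}
We do not show that the synthetic examples \eqref{eq:synthetic} are close in total
variation to products of fresh examples. Their role is played by the inequality
$|\Lambda(\omega_1,\ldots,\omega_{2\ell})|\le2^{n/2}\prod_i\|\omega_i\|_{\op}$. It holds
for every $G$ bounded by one, however $G$ depends on the data. The factor $2^{n/2}$ is
paid once, while the sampling error enters once for each factor that carries it.
\end{remark}

\section{Applications}

\subsection{Parities and functions of small spectral norm}

A function $c$ on $\mathbb F_2^n$ has an expansion
$c(x)=\sum_w c_w(-1)^{w\cdot x}$, and $\sum_w|c_w|$ is called its spectral norm. A
parity has spectral norm one. A decision tree with $W$ leaves labelled $\pm1$, whose
nodes test parities, has spectral norm at most $W$.

\begin{corollary}\label{cor:parity}
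Let $2\le K\le n$, $W\ge1$, $\varepsilon\in(0,1]$ and $\delta\in(0,1)$. Given
$m=n(2W/\varepsilon)^{O(K)}\log(2/\delta)$ examples from any distribution on
$\mathbb F_2^n\times\{-1,1\}$, one can find with probability at least $1-\delta$ a
classifier whose error exceeds by at most $\varepsilon$ that of the best
$\{-1,1\}$-valued function of spectral norm at most $W$. Training and evaluation take
time $2^{O(n/\log K)}\poly(m)$.
\end{corollary}

Parities shatter the $n$ coordinate vectors. Hence $\Omega(n)$ examples are necessary at
small fixed $\varepsilon$ and $\delta$, even with unlimited computation, and the first
row of Table~\ref{tab:regimes} has the optimal order.

\subsection{Quantum states}\label{sec:quantum}

Let $H$ be a commutative subgroup of the Pauli group that does not contain $-I$, given
by at most $q$ generators. The matrix $\Pi=|H|^{-1}\sum_{x\in H}x$ is an orthogonal
projection. The \emph{stabilizer measurement} $\Pi$ accepts a state $B_0$ with
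probability $\tr(B_0\Pi)$. This class contains the measurement of any Pauli observable.
It also contains every test that runs a Clifford circuit and asks whether a chosen set of
qubits shows a chosen string. An example consists of a random $\Pi$ and the outcome
$Y\in\{0,1\}$ of applying it to one fresh copy of $B_0$.

\begin{corollary}\label{cor:quantum}
Let $2\le K\le q$, $\varepsilon\in(0,1]$ and $\delta\in(0,1)$. Let $B_0$ be any
$q$-qubit state, and let $\Pi$ have any distribution over stabilizer measurements. From
$m=q(2/\varepsilon)^{O(K)}\log(2/\delta)$ examples, a classical algorithm finds with
probability at least $1-\delta$ a randomized predictor $\hat p$ such that
\[
\E\{\hat p(\Pi)-\tr(B_0\Pi)\}^2\le\varepsilon .
\]
Training and evaluation take time $2^{O(q/\log K)}\poly(m)$.
\end{corollary}

There is no condition on the rank, the entanglement or the circuit complexity of $B_0$.
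As in \citet{gollakota2022}, the problem contains learning parity with noise. Take
$B_0=|w\rangle\langle w|\otimes\mathrm{diag}(1-\pi,\pi)$ with a constant $\pi<1/2$, and
$\Pi=(I+\mathsf Z^x\otimes\mathsf Z)/2$ with $x$ uniform in $\mathbb F_2^{q-1}$. Here
$\mathsf Z=\mathrm{diag}(1,-1)$ and $\mathsf Z^x=\bigotimes_i\mathsf Z^{x_i}$. Then
$2Y-1$ is $(-1)^{w\cdot x}$, flipped with probability $\pi$. If
$\varepsilon\le(1-2\pi)^2/40$, Markov's inequality shows that $\sgn(\hat p-1/2)$ equals
this parity with probability at least $0.9$. Comparing predictions at two points that
differ in one coordinate, and taking majorities, recovers $w$. An exponent of smaller
order in the third or fourth row of Table~\ref{tab:regimes} would therefore improve on
the algorithm of \citet{lyubashevsky2005} or of \citet{blum2003}, respectively.

\section{Discussion}

The results are asymptotic, and we do not propose the procedure for practical
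dimensions. Its output is a prediction rule rather than a parity or a density matrix.
The rule stores tables of subexponential size and takes subexponential time to evaluate.
We do not know whether the same guarantees can be achieved by a rule that runs in
polynomial time.

Finiteness of the group matters. \citet{esfandiari2026} ask for nearly optimal sample
sizes when the frequencies on the Boolean cube are arbitrary real vectors.
Theorem~\ref{thm:groups} covers frequencies with a fixed common denominator, but it does
not answer their question, because sums of integer vectors have growing coordinates.
Measurements far from the stabilizer class are also outside our results.

\appendix
\section{Primary lemmas and propositions}

We first record standard facts about the norm $\|\cdot\|_{\op}$. Below, $\|\nu\|_1$ and
$\|\nu\|_2$ are taken with respect to counting measure.

\begin{lemma}\label{lem:norm}
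For all $\nu,\omega:\Gamma\to\mathbb R$ the following hold.
\begin{itemize}
\item[(i)] $\|\nu^\dagger\|_{\op}=\|\nu\|_{\op}$,
$\|\nu*\omega\|_{\op}\le\|\nu\|_{\op}\|\omega\|_{\op}$, and
$\|(\nu^\dagger*\nu)^{*\ell}\|_{\op}=\|\nu\|_{\op}^{2\ell}$.
\item[(ii)] $\|\nu\|_{\op}\le\|\nu\|_1\le2^{n/2}\|\nu\|_{\op}$.
\item[(iii)] $\|\sum_x\nu(x)\rho(x)\|\le\|\nu\|_{\op}$ for every finite-dimensional
unitary representation $\rho$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $\nu\mapsto\sum_x\nu(x)\lambda(x)$ sends convolutions to products and $\dagger$
to the adjoint, which gives (i). The first bound in (ii) is the triangle inequality. The
operator $\sum_x\nu(x)\lambda(x)$ sends $\delta_e$ to $\nu$, so
$\|\nu\|_2\le\|\nu\|_{\op}$, and the second bound follows from the Cauchy--Schwarz
inequality. For (iii), $\rho$ is a direct sum of irreducible representations, and each of
them occurs in $\lambda$.
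\end{proof}

\begin{lemma}\label{lem:conc}
If $S$ consists of $L$ independent examples from $D$, then for $\tau>0$,
\[
\pr(\|\nu_S-\nu_D\|_{\op}\ge\tau)\le2^{n+1}\exp(-L\tau^2/32).
\]
\end{lemma}

\begin{proof}
We use the matrix Hoeffding inequality \citep[Theorem 1.3]{tropp2012}: if
$W_1,\ldots,W_L$ are independent, centered, Hermitian $d\times d$ matrices with
$\|W_i\|\le v$, then the largest eigenvalue of $\sum_iW_i$ is at least $y\ge0$ with
probability at most $d\exp\{-y^2/(8Lv^2)\}$. Apply it to the Hermitian dilations of
$R_i\lambda(Z_i)-\E\{R\lambda(Z)\}$, with $d=2|\Gamma|$, $v=2$ and $y=L\tau$.
\end{proof}

The next lemma is the elimination method of \citet{blum2003}, as used for arbitrary
distributions by \citet{kalai2008}. Pairing examples conditionally on a key appears for
complex exponentials in \citet{esfandiari2026}. We need a version for matrices and give
the full proof.

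\begin{lemma}\label{lem:elim}
Assume (A2) and let $0<\theta\le1$. There is a procedure that, given examples from a
distribution $D$ on $\Gamma\times\{-1,1\}$, returns a function $G:\Gamma\to\{-1,0,1\}$.
Its number of examples, its running time and the time to evaluate $G$ are
$\poly\{M,n,(4/\theta)^{2^a}\}$. If $\bias(D)\ge\theta$, then
$\cor_D(G)\ge(\theta/4)^{2^a}$ with probability at least $0.9$.
\end{lemma}

\begin{proof}
Define classes $\mathcal G_j$ of functions on $A_j$ as follows. The class $\mathcal G_a$
contains only the constant $1$. The class $\mathcal G_{j-1}$ contains the functions
\begin{equation}\label{eq:table}
x\mapsto\sigma_k\,G'(y_k^{-1}x),\qquad k=\kappa_j(x),
\end{equation}
where $G'\in\mathcal G_j$ and each key $k$ has an entry
$(y_k,\sigma_k)\in A_{j-1}\times\{-1,1\}$ with $\kappa_j(y_k)=k$. A key may instead have
no entry, in which case the value is zero. These functions are well defined by
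\eqref{eq:chain}. The classes do not depend on the data, and
$|\mathcal G_j|\le(2^{n+1}+1)^{aM}\le2^{(n+2)aM}$.

Let $\theta_j=4(\theta/4)^{2^j}$, so that $\theta_0=\theta$ and
$\theta_j=(\theta_{j-1}/2)^2$. Put $\tau=\theta_a/(2a)$ and
$L=\lceil C_1naM/\tau^2\rceil$ for a large absolute constant $C_1$. Set $D_0=D$. For
$j=1,\ldots,a$, draw a list $E_{j-1}$ of $L$ independent examples from $D_{j-1}$. Let
$D_j$ be the law of $(Z'^{-1}Z,R'R)$, where a key is drawn with its frequency in
$E_{j-1}$, and $(Z,R)$ and $(Z',R')$ are then drawn independently from the members of
$E_{j-1}$ with that key. By \eqref{eq:chain}, the inputs of $D_j$ lie in $A_j$.

Apply Lemma~\ref{lem:conc} and Hoeffding's inequality to each list, conditionally on the
earlier lists. By a union bound, with probability at least $0.9$ we have, for all
$0\le j<a$,
\begin{equation}\label{eq:lists}
|\bias(E_j)-\bias(D_j)|\le\tau,\qquad
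\max_{G'\in\mathcal G_j}|\cor_{E_j}(G')-\cor_{D_j}(G')|\le\tau .
\end{equation}
Assume \eqref{eq:lists} and $\bias(D)\ge\theta$. Let $p_k$ be the frequency of key $k$ in
$E_{j-1}$, and let $Q_k$ be the average of $R\lambda(Z)$ over the members with that key.
Then
\[
\sum_x\nu_{D_j}(x)\lambda(x)=\sum_kp_kQ_k^*Q_k
\succeq\Big(\sum_kp_kQ_k\Big)^*\Big(\sum_kp_kQ_k\Big),
\]
because $\sum_kp_k\|Q_kv\|_2^2\ge\|\sum_kp_kQ_kv\|_2^2$ for every vector $v$. Hence
$\bias(D_j)\ge\bias(E_{j-1})^2$. As $\tau\le\theta_{j-1}/2$, induction gives
$\bias(D_j)\ge\theta_j$. For $j=a$ the displayed operator is positive semidefinite and
equals $\cor_{D_a}(1)$ times the identity. So $G_a=1$ satisfies
$\cor_{D_a}(G_a)\ge\theta_a$.

Now work backwards. Given $G_j$, define $G_{j-1}$ by \eqref{eq:table} with $G'=G_j$. For
each key $k$ present in $E_{j-1}$, take as $(y_k,\sigma_k)$ a member of $E_{j-1}$ with
that key which maximizes the sum of $R\,\sigma_kG_j(y_k^{-1}Z)$ over the members $(Z,R)$
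with that key. Other keys get no entry. A maximum is at least an average, so
$\cor_{E_{j-1}}(G_{j-1})\ge\cor_{D_j}(G_j)$. With \eqref{eq:lists}, this gives
\[
\cor_D(G_0)\ge\theta_a-a\tau=\theta_a/2\ge(\theta/4)^{2^a}.
\]
Return $G=G_0$. On every run, the cost is polynomial in $a$ and $L$.
\end{proof}

In the next two lemmas, the samples $S_1,S_2$ and the function $G:\Gamma\to\{-1,0,1\}$
are fixed. We write $\nu_1,\nu_2$ for the signed measures of the samples. For
$I\subseteq\{1,\ldots,2\ell\}$, let $\Lambda_I$ be the value of \eqref{eq:Lambda} with
$\nu_1$ in the positions of $I$ and $\nu_2$ elsewhere. The first lemma moves a
correlation from $S_1$ to $S_2$ in at least half of the positions.

\begin{lemma}\label{lem:transfer}
If $\|\nu_1-\nu_2\|_{\op}\le\zeta$ and $\Lambda(\nu_1,\ldots,\nu_1)\ge\alpha^{2\ell}$,
then $|\Lambda_I|\ge\beta^\ell$ for some $I$ with $|I|\le\ell$.
\end{lemma}

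\begin{proof}
The form \eqref{eq:Lambda} is the sum of $G$ against
$\omega_1^\dagger*\omega_2*\cdots*\omega_{2\ell-1}^\dagger*\omega_{2\ell}$. Since
$|G|\le1$, Lemma~\ref{lem:norm} gives
\begin{equation}\label{eq:key}
|\Lambda(\omega_1,\ldots,\omega_{2\ell})|\le2^{n/2}\prod_{i=1}^{2\ell}\|\omega_i\|_{\op}.
\end{equation}
Let $\Delta_J$ be the value of $\Lambda$ with $\nu_1-\nu_2$ in the positions of $J$ and
$\nu_2$ elsewhere. By multilinearity, $\Lambda(\nu_1,\ldots,\nu_1)=\sum_J\Delta_J$, a sum
of $4^\ell$ terms. We have $\|\nu_2\|_{\op}\le1$ and $\zeta\le1$, so \eqref{eq:key}
yields
\[
\sum_{|J|>\ell}|\Delta_J|\le4^\ell2^{n/2}\zeta^\ell=2^{-\ell}\alpha^{2\ell}
\le\alpha^{2\ell}/2 .
\]
Thus some $J$ with $|J|\le\ell$ has $|\Delta_J|\ge\alpha^{2\ell}/(2\cdot4^\ell)$.
Expanding once more gives $\Delta_J=\sum_{I\subseteq J}(-1)^{|J|-|I|}\Lambda_I$, which has
at most $2^\ell$ terms. One of them satisfies
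$|\Lambda_I|\ge\alpha^{2\ell}/(2\cdot8^\ell)\ge\beta^\ell$.
\end{proof}

The second lemma extracts a predictor for a single input. Its plan is that of Levin's
proof of the XOR lemma \citep{levin1987,goldreich1995}. We track second moments, so that
each position needs only $b$ labelled examples.

\begin{lemma}\label{lem:isolate}
Suppose that $|\Lambda_I|\ge\beta^\ell$ for some $I$ with $|I|\le\ell$. Then one trial in
Step 2 produces a candidate with $\cor_{S_2}(h)>\gamma/2$ with probability at least
$\gamma^{4\ell}$.
\end{lemma}

\begin{proof}
Let $i_1<\cdots<i_k$ be the positions outside $I$, so that $k\ge\ell$. For $0\le j\le k$,
let $F_j$ be the random value of $\Lambda$ with independent arguments of type (a) in the
positions of $I$, of type (b) in $i_1,\ldots,i_j$, and of type (c) in
$i_{j+1},\ldots,i_k$. Put $V_j=\E F_j^2$. Every argument has $\|\omega_i\|_1\le1$, so
$|F_j|\le1$. If $F_k$ is multiplied by the labels of the examples drawn from $S_1$, the
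product has expectation $\Lambda_I$. Hence
\[
V_0\le1,\qquad V_k\ge\Lambda_I^2\ge\beta^{2\ell}.
\]
Since $2\gamma=\beta^2/2$ and $k\ge\ell$,
\[
\sum_{j=1}^k(2\gamma)^{k-j}(V_j-2\gamma V_{j-1})=V_k-(2\gamma)^kV_0\ge\beta^{2\ell}/2 .
\]
The weights $(2\gamma)^{k-j}$ are positive and sum to at most two. We may therefore fix
$j$ with $V_j-2\gamma V_{j-1}\ge\beta^{2\ell}/4$.

Let $g$ be the random function obtained by placing $\delta_x$ in position $i_j$ and
drawing all other arguments as for $F_j$. Write $\mu=\cor_{S_2}(g)$, and let $v$ be the
average of $g^2$ over $S_2$. In distribution, $F_{j-1}$ is the value of $g$ at a random
input of $S_2$, and $F_j$ is an average of $b$ independent draws of $Rg(Z)$ from $S_2$.
Conditioning on $g$, we get
\[
V_{j-1}=\E v,\qquad V_j\le\E(\mu^2+v/b)\le\E\mu^2+\gamma\,\E v .
\]
It follows that $\E(\mu^2-\gamma v)\ge V_j-2\gamma V_{j-1}\ge\beta^{2\ell}/4$. Because
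$\mu^2-\gamma v\le1$,
\begin{equation}\label{eq:R2}
\pr(\mu^2>\gamma v)\ge\beta^{2\ell}/4 .
\end{equation}

Suppose that $\mu^2>\gamma v$, which forces $v>0$. The least squares regression of $R$ on
$g(Z)$ over $S_2$ has slope $\mu/v$ and mean squared error $1-\mu^2/v<1-\gamma$. Clipping
does not increase this error. So $\tilde g=\clip(\mu g/v)$ satisfies
$1-2\cor_{S_2}(\tilde g)<1-\gamma$, that is, $\cor_{S_2}(\tilde g)>\gamma/2$. Moreover,
\[
\tilde g(x)=\int_0^1\sgn(\mu)\sgn\{g(x)\}\,1\{|g(x)|>yv/|\mu|\}\,dy .
\]
The values of $g$ are multiples of $b^{-2\ell}$ in $[-1,1]$. For each $y$, the integrand
is therefore either zero or one of the $2b^{2\ell}$ functions \eqref{eq:candidate}. At
least one of these has correlation greater than $\gamma/2$ on $S_2$.

A trial selects the position $i_j$ and the required types with probability at least
$(2\ell)^{-1}9^{-\ell}$. By \eqref{eq:R2}, it succeeds with probability at least
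\[
\frac{1}{2\ell\,9^\ell}\cdot\frac{\beta^{2\ell}}{4}\cdot\frac{1}{2b^{2\ell}}
\ge\Big(\frac{\gamma^3}{144}\Big)^{\ell}\ge\gamma^{4\ell},
\]
where we used $\beta^2=4\gamma$, $b\le2/\gamma$, $16\ell\le16^\ell$ and
$\gamma\le1/144$.
\end{proof}

These lemmas combine into the guarantee for the weak learner.

\begin{proposition}\label{prop:weak}
Assume (A2). The weak learner uses $2m_0\le n(2/\varepsilon)^{O(a2^a)}$ examples. It runs
in time $\poly(M,2^{n/a},m_0)$, and its output $h$ can be evaluated within the same
bound. If $\bias(D)\ge\varepsilon/2$, then $\cor_D(h)\ge\gamma/4$ with probability at
least $1/2$.
\end{proposition}

\begin{proof}
From \eqref{eq:param} we have $\alpha\le1/64$ and
\begin{equation}\label{eq:sizes}
\gamma\ge\alpha^6,\qquad \ell\le n,\qquad \zeta^{-2}\le64\alpha^{-4-a},\qquad
\alpha^{-\ell}\le2^{n/a}/\alpha .
\end{equation}
This gives the bound on $m_0$. For $\theta=(\varepsilon/4)^{2\ell}$ we have
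$(\theta/4)^{2^a}\ge\alpha^{2\ell}$, so Step 1 takes time
$\poly(M,m_0,\alpha^{-\ell})$. There are $N=\alpha^{-O(\ell)}$ candidates, and one value
of a candidate needs at most $b^{2\ell}=\alpha^{-O(\ell)}$ values of $G$. The time bounds
follow from \eqref{eq:sizes}.

Now let $\bias(D)\ge\varepsilon/2$. We exclude four events, each of probability at most
$0.1$ when $C_0$ is large.

First, by Lemma~\ref{lem:conc} we may assume that $\|\nu_i-\nu_D\|_{\op}\le\zeta/2$ for
$i=1,2$. Then $\|\nu_1-\nu_2\|_{\op}\le\zeta$ and $\|\nu_1\|_{\op}\ge\varepsilon/4$.

Second, given the two samples, the synthetic examples are independent with signed measure
$(\nu_1^\dagger*\nu_1)^{*\ell}$. Their bias is at least $\theta$ by
Lemma~\ref{lem:norm}(i), and their correlation with $G$ is
$\Lambda(\nu_1,\ldots,\nu_1)$. By Lemma~\ref{lem:elim} we may assume that this is at
least $\alpha^{2\ell}$.

Third, Lemmas~\ref{lem:transfer} and \ref{lem:isolate} now apply. Except with probability
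$(1-\gamma^{4\ell})^N\le\exp(-3)$, some candidate has $\cor_{S_2}(h)>\gamma/2$.

Fourth, we bound the sampling error of the candidates, without conditioning on the
preceding events. Fix a trial. It reads at most $2\ell b$ examples of $S_2$, at indices
chosen independently of the data, and $G$ does not depend on $S_2$. Condition on $S_1$,
on all internal random choices, and on the examples read by this trial. Its candidate $h$
is then fixed, and the other examples of $S_2$ are independent draws from $D$. The
examples that were read contribute at most $4\ell b/m_0\le\gamma/8$ in absolute value to
$\cor_{S_2}(h)-\cor_D(h)$. Hoeffding's inequality for the others gives
\[
\pr\{|\cor_{S_2}(h)-\cor_D(h)|>\gamma/4\}\le2\exp(-m_0\gamma^2/128).
\]
Since $\ln N\le6n/\gamma$ and $m_0\gamma^2\ge C_0n/\gamma$, we may assume that the error
is at most $\gamma/4$ for all $N$ candidates.

Outside these four events, the returned candidate has
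$\cor_D(h)\ge\gamma/2-\gamma/4=\gamma/4$.
\end{proof}

\section{Proof of Theorems}\label{app:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider one round, conditionally on the earlier rounds. Its distribution $D$ satisfies
\begin{equation}\label{eq:half}
\bias(D)=\tfrac12\|\E\{r\lambda(X)\}\|,\qquad \cor_D(h)=\tfrac12\E\{rh(X)\}
\end{equation}
for every function $h$ on $\Gamma$. Call the round good if all $t+2$ estimates are
accurate to within $\gamma/16$ and, in case $\bias(D)\ge\varepsilon/2$, some run of the
weak learner returns $h$ with $\cor_D(h)\ge\gamma/4$. By Hoeffding's inequality, a
sample of size $O[\gamma^{-2}\log\{4T(t+2)/\delta\}]$ makes the first requirement fail
with probability at most $\delta/(2T)$. By Proposition~\ref{prop:weak}, the second fails
with probability at most $2^{-t}\le\delta/(2T)$. So all rounds are good with probability
at least $1-\delta$, and we assume that they are.

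At an update, the estimate has the correct sign and $|\E\{rh(X)\}|\ge\gamma/8$. We have
$|h|\le1$, and clipping cannot increase the distance to $Y\in[-1,1]$. The update
\eqref{eq:update} therefore lowers $\E r^2$ by at least
$2(\gamma/8)^2-(\gamma/8)^2=\gamma^2/64$. Initially $\E r^2\le1$, so the stopping rule is
met within $T$ rounds.

When the procedure stops, every tested function has
$|\E\{rh(X)\}|<\gamma/4+\gamma/16<\gamma/2\le\varepsilon$. This proves the last two
inequalities in \eqref{eq:normal}. If the first one failed, \eqref{eq:half} would give
$\bias(D)>\varepsilon/2$. Some tested $h$ would then have $\E\{rh(X)\}\ge\gamma/2$, a
contradiction.

There are at most $Tt$ runs of the weak learner and $T$ estimation samples, where
$T=O(\alpha^{-12})$. The sample bound follows from Proposition~\ref{prop:weak}. To
evaluate $\hat f$ at a point, replay the updates in order, keeping the current value.
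This needs at most $sT$ evaluations of weak hypotheses, and the time bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:risk}]
Apply Lemma~\ref{lem:norm}(iii) to $\nu(x)=s^{-1}\sum_i\E(r1\{X_i=x\})$. By the duality
of the nuclear and spectral norms,
\[
|\E(rf_B)|=|\langle B,\E\{r\rho(X)\}\rangle|
\le\|B\|_*\,\|\E\{r\lambda(X)\}\|\le\varepsilon\|B\|_* ,
\]
where we suppress the argument $X$ of scalar functions. Hence
\[
\E(Y-f_B)^2=\E r^2+2\E\{r(\hat f-f_B)\}+\E(\hat f-f_B)^2
\ge\E r^2-2\varepsilon(1+\|B\|_*),
\]
which is \eqref{eq:sq}. For \eqref{eq:class}, note that $\hat f(c-\sgn\hat f)\le0$ at
every point and that $|r|\le2$. Therefore
\begin{align*}
2\{\pr(Y\ne\sgn\hat f)-\pr(Y\ne c)\}
&=\E\{Y(c-\sgn\hat f)\}\le\E\{r(c-\sgn\hat f)\}\\
&\le2\E|c-f_B|+\varepsilon\|B\|_*+\varepsilon .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Let $a$ be the largest integer with $a2^a\le K$. Then $1\le a\le n$ and
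$\log K\le2(a+1)\le4a$. By Theorem~\ref{thm:main}, it suffices to give a chain of length
$a$ and width $\poly(n)2^{O(n/a)}$.

\emph{Abelian groups.} We use intervals within the cyclic factors, as in
\citet{wagner2002}. Let $L=2^{\lceil n/a\rceil}$. Each $A_j$ will be a box $\prod_iI_i$
containing zero, where $I_i$ is a set of consecutive residues in the $i$th factor. If
$|A_{j-1}|\le4L$, use the element itself as its key and put $A_j=\{0\}$. Otherwise, let
$i$ be the first index with $|I_1|\cdots|I_i|>4L$. Put
$Q=|I_1|\cdots|I_{i-1}|\le4L$ and $p=\lceil4L/Q\rceil$, so that $p\le|I_i|$. Split $I_i$
into $p$ intervals, each of size at most $\lceil|I_i|/p\rceil\le2|I_i|/p$. The key records
the first $i-1$ coordinates and the interval containing the $i$th. There are at most
$Qp\le8L$ keys.

If two elements share a key, their difference vanishes in the first $i-1$ coordinates,
and its $i$th coordinate lies in a fixed interval around zero with at most $4|I_i|/p$
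residues. The later coordinates need no restriction: by induction, every box consists of
some factors $\{0\}$, then one interval, then full cyclic factors, and the choice of $i$
implies $|I_i|>1$. We thus obtain a box $A_j$ of the same form that satisfies
\eqref{eq:chain}, with
\[
|A_j|\le4|A_{j-1}|/(Qp)\le|A_{j-1}|/L .
\]
Since $L^a\ge|\Gamma|$, we have $A_a=\{0\}$.

\emph{Pauli groups.} Write an element uniquely as $\mathrm i^{c}\mathsf X^u\mathsf Z^v$,
with $u,v\in\mathbb F_2^q$ and $c\in\{0,1,2,3\}$, where $\mathsf X$ and $\mathsf Z$ are
the bit flip and phase flip matrices. Encode it by the $n=2q+2$ bits
$(u,v,c\bmod2,\lfloor c/2\rfloor)$. If $x$ and $y$ agree in their first $k$ bits, then the
first $k$ bits of $y^{-1}x$ vanish. For $k\le2q$, this holds because the map to $(u,v)$ is
a homomorphism. For $k>2q$, it holds because $y^{-1}x$ is the quotient of the two scalar
factors. Let $A_j$ consist of the elements whose first $\min(n,j\lceil n/a\rceil)$ bits
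vanish, and let $\kappa_j$ read the $j$th block of $\lceil n/a\rceil$ bits, or the part of
it that exists. The width is at most $2^{\lceil n/a\rceil}$.

\emph{Symmetric groups.} For permutations of $d$ points, let $A_j$ be the subgroup fixing
each of the first $\min(d,j\lceil d/a\rceil)$ points. Let $\kappa_j$ list the images of the
$j$th block of points. Then \eqref{eq:chain} holds. Since $d^d\le(d!)^2$ and $d\le n+1$,
the width is at most $d^{\lceil d/a\rceil}\le(n+1)2^{2n/a}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:parity}]
Let $\rho(x)$ be the diagonal matrix with entries $(-1)^{w\cdot x}$, and let $B$ be
diagonal with entries $c_w$. Then $c=f_B$ and $\|B\|_*\le W$. Apply
Theorem~\ref{thm:groups} with $s=1$ and accuracy $2\varepsilon/(1+W)$, and use
\eqref{eq:class}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quantum}]
Let $s=\lceil2/\varepsilon\rceil$. Given $\Pi$, form $X$ from $s$ independent uniform
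elements of its group $H$. Each is the product of a uniformly random subset of the
generators. Let $\rho$ be the defining representation of the Pauli group, and write
$p=\tr(B_0\Pi)$. Given $\Pi$, the variable $f_{B_0}(X)$ is an average of $s$ independent
variables in $[-1,1]$ with mean $p$. Hence $\E\{f_{B_0}(X)-p\}^2\le1/s$.

Given $\Pi$, the outcome $Y$ has mean $p$ and is independent of $X$. So every function
$f$ on $\Gamma^s$ satisfies
\[
\E\{Y-f(X)\}^2=\E(Y-p)^2+\E\{f(X)-p\}^2 .
\]
Apply Theorem~\ref{thm:groups} to $(X,Y)$ with accuracy $\varepsilon/8$. Define
$\hat p(\Pi)=\hat f(X)$, with $X$ freshly drawn from $\Pi$. Since $\|B_0\|_*=1$,
inequality \eqref{eq:sq} gives
\[
\E\{\hat p(\Pi)-p\}^2\le\E\{f_{B_0}(X)-p\}^2+\varepsilon/2\le\varepsilon .\qedhere
\]
\end{proof}

\end{document}
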